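# THREE WHEELS DETERMINE EVERY WEIGHT SYSTEM FOR 3-GRAPHS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, modulo the AS- and IHX-relations, every connected cubic graph is a linear combination of the connected closures of products of wheels with 2, 4 and 6 spokes. Two wheels do not suffice. It follows that all Chern numbers of an irreducible compact hyperkähler manifold are universal polynomials in the normalized intersection numbers of $c_2$, $c_4$, $c_6$ with powers of the symplectic form and its conjugate. In complex dimension $2n$ the Chern numbers depend on only $O(n^2)$ parameters. It also follows that a reductive metric Lie algebra is determined by its dimension and the joint Gaussian moments of three traces. The main tools are a reduction of diagrams to ladders and a Gaussian integral over the Lie superalgebra $D(2,1;\alpha)$.

## 1. Introduction

By a *3-graph* we mean a connected cubic graph with a cyclic order of the half-edges at each vertex. For $n\ge1$, let $\Gamma_n$ be the rational span of the 3-graphs with $2n$ vertices, modulo the AS- and IHX-relations [1], [4]. Put $\Gamma:=\bigoplus_n\Gamma_n$. A *weight system* is a linear function on $\Gamma$, extended multiplicatively to disjoint unions.

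Metric Lie algebras give weight systems. Schrijver [15] characterized these, and showed that a reductive metric Lie algebra is determined by its dimension and its weight system. Hyperkähler manifolds also give weight systems, by work of Rozansky and Witten [13]. In both cases one would like to know how much information the values on all 3-graphs contain.

The values that are easiest to interpret come from wheels. The *wheel* $w_k$ is a circuit of length $k$ with a leg at each vertex. If $W$ is a product (disjoint union) of wheels, its *closure* $\langle W\rangle$ is the sum over all ways of joining its legs in pairs. The sum of the connected terms is denoted by $\langle W\rangle_c$. For a Lie algebra, $\langle W\rangle$ evaluates to a Gaussian moment of the traces $\operatorname{tr}(\operatorname{ad}x)^k$. For a hyperkähler manifold it evaluates to a characteristic number (Hitchin and Sawon [6]). Sawon [14] studied in low degrees which graphs can be expressed by such closures; see also [12]. We show that all graphs can, and that the three smallest even wheels are enough.

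**Theorem.** *For each $n\ge1$, the space $\Gamma_n$ is spanned by the elements*
$$\langle w_2^aw_4^bw_6^c\rangle_c\qquad\text{with } a+2b+3c=n. \tag{1}$$
*For $n\ge2$, those with $a=0$ and $b\ge2$ form a basis of $\Gamma_n$ modulo the span of the 3-graphs that have a double edge.*

Closures and connected closures are polynomials in each other, as moments and cumulants are. So a weight system is determined by its values on the $\langle w_2^aw_4^bw_6^c\rangle$.

No two wheels suffice. Indeed, $w_2$ is needed for $n=1$. Together with one further wheel it yields at most one dimension of the quotient in the theorem, and for $n=10$ this quotient has dimension 2.

Combining the theorem with the uniqueness theorem of [15] gives:

**Corollary 1.** *A complex reductive metric Lie algebra is determined, up to isomorphism, by its dimension and the joint Gaussian moments of $\operatorname{tr}(\operatorname{ad}x)^2$, $\operatorname{tr}(\operatorname{ad}x)^4$ and $\operatorname{tr}(\operatorname{ad}x)^6$.*

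Here Gaussian moments are defined by Wick's rule, with the inverse of the metric as covariance.

Next let $X$ be an irreducible compact hyperkähler manifold of complex dimension $2n$, with holomorphic symplectic form $\sigma$. Its odd Chern classes vanish rationally, so it has $p(n)$ Chern numbers, where $p$ is the partition function. For a polynomial $M$ in the Chern classes, of complex degree $2k\le 2n$, put
$$[M]:=\frac{n!}{(n-k)!}\cdot\frac{\int_XM\,(\sigma\bar\sigma)^{n-k}}{\int_X(\sigma\bar\sigma)^n}.$$
We scale $\sigma$ so that $\int_X(\sigma\bar\sigma)^n=n!$. Then $[M]=\int_XM$ if $k=n$.

**Corollary 2.** (i) *For each monomial $M$ of complex degree $2k$ in the Chern classes, $[M]$ is a polynomial in the numbers $[c_2^ac_4^bc_6^c]$ with $a+2b+3c\le k$. The polynomial has rational coefficients and depends neither on $X$ nor on $n$. In particular, these numbers determine all Chern numbers of $X$, including its Euler characteristic.*

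(ii) *The vectors of Chern numbers of all such manifolds of dimension $2n$ lie in an algebraic subvariety of $\mathbb C^{p(n)}$ of dimension $O(n^2)$, defined by the AS- and IHX-relations alone. It is a proper subvariety for each $n\ge6$.*

To derive this, we use the following form of Rozansky–Witten theory ([6], [7], [12]). There is a weight system $\beta_X$ such that, whenever $i_1+\dots+i_r\le n$,
$$\beta_X(\langle w_{2i_1}\cdots w_{2i_r}\rangle)=\pm\Big[\prod_{j=1}^r(2i_j)!\,\mathrm{ch}_{2i_j}(X)\Big], \tag{2}$$
with a sign depending only on $i_1,\dots,i_r$. The classes $\mathrm{ch}_2,\mathrm{ch}_4,\mathrm{ch}_6$ are polynomials in $c_2,c_4,c_6$. So the theorem gives (i). For the same reason, the numbers in (i) determine all Rozansky–Witten invariants of $X$.

By (2), the Chern numbers are universal polynomials in the values of $\beta_X$ on a basis of $\Gamma_1\oplus\dots\oplus\Gamma_n$. In Section 2 we obtain $\dim\Gamma_k=O(k)$, which gives the first statement of (ii). We also obtain $\dim\Gamma_k\le1+p_3(k-4)$, where $p_3$ counts partitions into parts at most 3.

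Now $p(k)-p(k-1)$ counts the partitions of $k$ without a part 1. Of these, $p_3(k-4)$ have exactly one part larger than 3. For $k\ge2$ at least one has no such part, and for $k=6$ there are two. Hence $\sum_{k\le n}\dim\Gamma_k<p(n)$ for $n\ge6$, which completes (ii).

Corollary 2 uses the numbers $[M]$ of all degrees. We do not show that the Chern numbers alone determine the Rozansky–Witten invariants. Nor do we obtain an analogue of the theorem for the diagrams with arbitrarily many legs that govern knot invariants.

We now list the known results used in the proof. Let $F_k$ be the rational span of the connected uni-trivalent diagrams with $k$ labeled legs, modulo AS and IHX. From here on, 'vertex' means trivalent vertex. *Vogel's algebra* $\Lambda$ consists of the elements of $F_3$ that are alternating in the legs.

The triangle with three legs is denoted by $t$. A *ladder* consists of two paths, the rails, joined by rungs. If the ladder has $j$ rungs, then joining the two ends of one rail to a new vertex that carries a leg gives $x_j\in\Lambda$, of degree $j$. With suitable signs, $x_1=2t$ and $x_2=t^2$. Let $\theta\in\Gamma_1$ be the theta graph.

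The following facts are due to Vogel [16]. For (V1) see also [3], and for (V2) see also Kneissler [9].

- **(V1)** $F_1=0$, and each element of $F_2$ is symmetric in its legs. Inserting an element of $\Lambda$ at a vertex of a connected diagram gives a result independent of the vertex. This makes $\Lambda$ a commutative graded algebra, and $\mu\mapsto\mu\theta$ is a bijection $\Lambda_{n-1}\to\Gamma_n$.
- **(V2)** The subalgebra of $\Lambda$ generated by the $x_j$ is a quotient of the graded algebra $R_0:=\mathbb Q[t]\oplus\omega\mathbb Q[t,s,\omega]$, where $t,s,\omega$ have degrees $1,2,3$. The quotient map sends $t$ to $t$ and has nonzero kernel.
- **(V3)** Let $\mathfrak g=D(2,1;\alpha)$, with the parameters $\lambda_1,\lambda_2,\lambda_3$ of Section 3. Each $\mu\in\Lambda$ evaluates in $\mathfrak g$ to a scalar $\chi(\mu)$ times the structure tensor, and $\chi$ is an algebra homomorphism. One has $\chi(t)=0$, and $\chi(x_5)$ is a nonzero constant times $\lambda_1\lambda_2\lambda_3(\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3)$.

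Note that $\pm x_j\theta$ is the prism with $j+1$ rungs. For $n\ge2$, the space $t\Gamma_{n-1}$ is the span of the 3-graphs with a double edge.

In Section 2 we prove that the $x_j$ generate $\Lambda$, as Vogel conjectured. This bounds $\Gamma/t\Gamma$ from above. The argument is in the spirit of Kostrikin's sandwich calculations [10], and its last step is close to the ladder relations of [16] and [8].

In Section 3 we show that three wheels attain the bound. Wheels were evaluated on $D(2,1;\alpha)$ before by Lieberum [11]. Our integration method rests on the invariant integral of a Lie superalgebra (cf. Gorelik [5]).

## 2. Proof of the theorem: the upper bound

The *distance* $d(a,b)$ of two legs is the least number of vertices on a path joining them. A *fork* is a pair of legs at distance 1. In $F_k$ we consider the subspaces spanned by the following diagrams:

- $S$: the diagrams with a fork;
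- $N_b$: the diagrams in which leg $b$ has distance at most 2 from some other leg;
- $A_{ab}$: the diagrams with $d(a,b)\le3$.

Put $N:=\sum_bN_b$. Let $\tau_{uv}$ interchange the labels $u$ and $v$, and let $\operatorname{Alt}$ be the projection onto the elements that are alternating in all legs. Let $\Omega_{uv}$ add an edge that joins a new vertex on leg $u$ to a new vertex on leg $v$. The IHX-relation gives
$$\Omega_{uv}(1-\tau_{uv})F_k\subseteq S,\qquad\text{hence}\qquad\Omega_{uv}\operatorname{Alt}F_k\subseteq S. \tag{3}$$

We will use the standard *invariance* property. If an extra edge is attached in turn to each leg of a diagram, always with the same orientation, then the sum of the results is 0. It implies:

$$\text{if deleting the vertex at a leg $a$ disconnects $G$, then $G\in S$.} \tag{4}$$

Indeed, by invariance we can slide $a$ across one of the two parts, onto the other legs of that part.

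Each vertex on a path between two legs has a third half-edge, which we call a *branch* of the path. By IHX, interchanging two consecutive branches changes the diagram by one *error term*. In this term the two branches meet in a new vertex off the path, and the path has one vertex fewer.

**Proposition 1.** *Let $G$ be a connected diagram.*

(i) *If a path from leg $b$ to leg $u$ has three vertices, then modulo $N_b$ its branches may be permuted, and $\tau_{bu}G\equiv-G$.*

(ii) *Suppose that a path from $b$ to $u$ has at most three vertices, and that one of its branches leads to a vertex off the path that carries a leg. Then $G\in N_b$.*

(iii) *If $\{u,v\}$ is a fork not containing $b$, and $d(b,u)\le4$, then $G\in N_b$.*

**Proof.** (i) All error terms have $d(b,u)\le2$. Interchanging $b$ and $u$ amounts to reversing the order of the branches and the orientations of three vertices.

(ii) Move the given branch next to $b$. The leg it leads to then has distance at most 2 from $b$. All error terms have $d(b,u)\le2$.

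(iii) The leg $v$ is a branch of a shortest path from $b$ to $u$. Move it next to $b$. Then $\{b,v\}$ is a fork, and (ii) applies to each error term. ∎

**Proposition 2.** *Let $k\ge3$. For all distinct legs $a,b$,*
$$N=N_b\qquad\text{and}\qquad F_k=N+A_{ab}.$$
*Moreover, $G-\operatorname{Alt}G\in N$ for each $G\in F_k$.*

**Proof.** All these spaces are graded by the number of vertices. We apply induction on this number, for all $k\ge3$ simultaneously. The case of one vertex is trivial. In each degree, the last statement follows from the second equality, since by Proposition 1(i) each transposition then acts as $-1$ on $F_k/N$.

*Step 1: $S\subseteq N_b$.* Let $G$ have a fork $\{u,v\}$, which we may assume does not contain $b$. Replace the fork by a single leg $z$, obtaining a diagram $Z$.

If $k=3$, then $Z$ has only the legs $z$ and $b$, and invariance moves $u$ onto the leg $b$. If $k\ge4$, then by induction $Z\in N_b+A_{bz}$. So we may assume that in $Z$ either $b$ has distance at most 2 from a leg other than $z$, or $d(b,z)\le3$. In the first case $G\in N_b$ directly. In the second case Proposition 1(iii) applies.

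*Step 2: $N\subseteq N_b$.* Let $d(u,v)=2$ in $G$, with $b\notin\{u,v\}$. Write $G=\pm\Omega_{uv}H$. If $H$ is disconnected, then $G\in S$ by (4).

Otherwise, by induction, $H$ is the sum of an alternating element and an element of $N_b$. By (3), the alternating element contributes an element of $S$. So we may assume that in $H$ the leg $b$ has distance at most 2 from some leg $c$. If $c\notin\{u,v\}$, the same holds in $G$. If $c\in\{u,v\}$, Proposition 1(ii) applies to $G$, with the added edge as the branch. Together with Step 1 this gives $N=N_b$.

*Step 3: $A_{bc}\subseteq N+A_{ab}$ for distinct legs $a,b,c$.* Let $d(b,c)=3$ in $G$. Delete a shortest path from $b$ to $c$. This leaves a diagram $H$ in which the three branches have become legs $y_1,y_2,y_3$. By Proposition 1(i), we may permute the $y_i$ modulo $N$.

If $H$ is disconnected, some component contains exactly one $y_i$. Placing this branch next to $b$ gives $G\in N$ by (4).

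If $H$ is connected, replace it by its symmetrization in $y_1,y_2,y_3$. This is annihilated by $\operatorname{Alt}$, so by induction it belongs to $N_a$. Thus we may assume that in $H$ the leg $a$ has distance at most 2 from another leg. If that leg is a leg of $G$, then $G\in N$. If it is some $y_i$, place $y_i$ next to $b$. Then $d(a,b)\le3$.

*Step 4: $F_k=N+A_{ab}$.* By Step 3, the space $A:=N+A_{ab}$ does not depend on the pair $a,b$. Let $G$ be any connected diagram, with distinct legs $a,b,c$. Delete $a$ and its vertex, obtaining a diagram $H$ with two new legs.

If $H$ is disconnected, then $G\in S$ by (4). Otherwise, by induction, $H\in N_b+A_{bc}$. Restoring the vertex writes $G$ as a combination of diagrams in which $b$ has distance at most 3 from another leg. So $G\in A$. ∎

**Proposition 3.** *We have $F_3=\Lambda$. Moreover, $F_4$ is the sum of $\operatorname{Alt}F_4$ and the $\Lambda$-span of the ladders, with their legs labeled in all ways.*

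**Proof.** By Proposition 2, (3), (4) and induction on the number of vertices, for $k\ge3$
$$F_k=\operatorname{Alt}F_k+\sum_w wS, \tag{5}$$
where $w$ ranges over all words in the operators $\Omega_{uv}$.

Let $k=3$. An element of $S$ is a combination of terms which, in Lie notation, have the form $Z([u,v],b)$ with $Z\in F_2$. By invariance and (V1),
$$Z([u,v],b)=-Z(v,[u,b])=-Z([u,b],v).$$
So $S$ consists of alternating elements. By (3) and (5), $F_3=\Lambda$.

Let $k=4$. Then $S$ is the $\Lambda$-span of the trees. Let $L_j$ be the sum of the spaces $wS$ over words of length at most $j$, and put $L_{-1}:=0$.

By invariance, for each $u$ the operator $\sum_{v\ne u}\Omega_{uv}$ equals the same rational multiple of $t$. It follows that $\Omega_{12}=\Omega_{34}$, $\Omega_{13}=\Omega_{24}$ and $\Omega_{14}=\Omega_{23}$. Call these operators $B_1,B_2,B_3$. They commute with $\Lambda$, and their sum preserves each $L_j$.

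The trees span the 2-dimensional irreducible representation of $S_4$. It is spanned by vectors $u_1,u_2,u_3$ with sum 0, which $S_4$ permutes in the same way as $B_1,B_2,B_3$. Put $v_i^j:=B_i^ju_i$. We claim that
$$L_j=L_{j-1}+\sum_i\Lambda v_i^j,$$
and that modulo $L_{j-1}$
$$v_1^j+v_2^j+v_3^j\equiv0\quad(j\text{ even}),\qquad v_1^j\equiv v_2^j\equiv v_3^j\quad(j\text{ odd}).$$

This holds for $j=0$. Assume it for $j$, and compute modulo $L_j$.

If $j$ is odd, then $B_iv_l^j\equiv v_i^{j+1}$ for all $i,l$. Summing over $i$ gives $\sum_iv_i^{j+1}\equiv0$.

If $j$ is even, note that $\tau_{12}$ interchanges $v_2^j$ and $v_3^j$. By (3),
$$B_1v_2^j\equiv B_1v_3^j\equiv-\tfrac12v_1^{j+1},$$
and similarly for $B_2$ and $B_3$. Now $(B_1+B_2+B_3)v_1^j\equiv0$ gives $2v_1^{j+1}\equiv v_2^{j+1}+v_3^{j+1}$. By symmetry the three elements $v_i^{j+1}$ are congruent. In both cases the claim follows for $j+1$.

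Finally, by (3), $v_i^j$ is modulo $S$ a multiple of a ladder with $j+1$ rungs. The trees themselves are ladders with one rung. ∎

**Proposition 4.** *The algebra $\Lambda$ is generated by the $x_j$.*

**Proof.** By (V1) and induction on the degree, it suffices to show that each 3-graph $G$ with at least four vertices belongs to $\sum_{j\ge1}\Lambda x_j\theta$. If $G$ has a loop, then $G=0$. If $G$ has a double edge, then $G\in t\Gamma$.

So let $G$ be simple. Take a deepest leaf $u$ of a depth-first search tree, with parent $v$. Any other child of $v$ is a leaf, and hence is adjacent to a proper ancestor of $v$. So $G-u-v$ is connected. Thus $G$ arises by gluing a four-legged tree to an element of $F_4$.

By IHX, gluing a tree to an alternating element gives 0. By Proposition 3, it remains to glue a tree to a ladder. The trees are spanned by two elements. One joins the two rails at each end of the ladder; this creates a triangle or a double edge, and so gives an element of $t\Gamma$. The other closes both rails and adds a rung, and so gives a prism. ∎

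By (V2), $\Lambda$ is therefore a quotient of $R_0$. This gives $\dim\Gamma_k\le1+p_3(k-4)$.

The Hilbert series of the domain $R_0$ has a triple pole at 1 and at most simple poles at other roots of unity. Dividing by a nonzero homogeneous element of the kernel lowers the order of the pole at 1. Hence $\dim\Gamma_k=O(k)$.

Finally, $R_0/tR_0=\mathbb Q\oplus\omega\mathbb Q[s,\omega]$. Let $d(m)$ be the number of solutions of $2b+3c=m$ in nonnegative integers. Then
$$\dim(\Gamma_n/t\Gamma_{n-1})\le d(n-4)\qquad\text{for }n\ge2. \tag{6}$$

## 3. Proof of the theorem: independence of the wheels

Let $\mathfrak g=D(2,1;\alpha)$. Its even part is $\mathfrak g_0=\mathfrak s_1\oplus\mathfrak s_2\oplus\mathfrak s_3$, with $\mathfrak s_i\cong\mathfrak{sl}(2)$. Its odd part $\mathfrak g_1$ is the tensor product of the three standard modules.

In suitable coordinates $z_1,z_2,z_3$ on a Cartan subalgebra, the even roots are $\pm2z_i$ and the odd roots are $\pm z_1\pm z_2\pm z_3$. The inverse metric satisfies $(z_i,z_j)=\lambda_i\delta_{ij}$. Here $\lambda_1,\lambda_2,\lambda_3$ can be any nonzero complex numbers with sum 0.

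Let $y_i$ be the invariant quadratic form on $\mathfrak s_i$ that extends $z_i^2$. Let $e_1,e_2,e_3$ be the elementary symmetric polynomials in $y_1,y_2,y_3$, and put $\Pi:=e_1^2-4e_2$. We identify $w_k$ with the polynomial $\operatorname{str}(\operatorname{ad}x)^k$ on $\mathfrak g$. Computing with the roots gives, on $\mathfrak g_0$,
$$\det(\operatorname{ad}x|_{\mathfrak g_1})=\Pi^2,\qquad w_4=24\,\Pi,\qquad w_6=120\,e_1\Pi. \tag{7}$$

Let $E$ be the Gaussian functional, given by Wick's rule, on the algebra $\mathcal O(\mathfrak g)$ of polynomial superfunctions. It is $\mathfrak g$-invariant. Let $E_0$ be the corresponding functional on $\mathcal O(\mathfrak g_0)$. Since $\dim\mathfrak s_i=3$,
$$E_0(y_1^{k_1}y_2^{k_2}y_3^{k_3})=\prod_{i=1}^3(2k_i+1)!!\,\lambda_i^{k_i}. \tag{8}$$

Every element of $\Gamma$ evaluates to 0 in $\mathfrak g$, since $\theta$ does. So we use instead the function $\chi(\mu\theta):=\chi(\mu)$ on $\Gamma$, which vanishes on $t\Gamma$.

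**Proposition 5.** *There is a number $\kappa$, depending only on $\lambda_1,\lambda_2,\lambda_3$, such that for each product $W$ of at least two wheels from $\{w_4,w_6\}$,*
$$\chi(\langle w_4W\rangle_c)=\kappa\,E_0(w_4W/\Pi^2).$$

**Proof.** Let $M:=\mathfrak g\otimes\bigwedge^2\mathfrak g$, and let $\gamma\in M$ be the structure tensor. Identify skew operators with elements of $\bigwedge^2\mathfrak g$. Then
$$\Phi(x):=W(x)\cdot x\otimes(\operatorname{ad}x)^3$$
is a $\mathfrak g$-invariant element of $\mathcal O(\mathfrak g)\otimes M$. It is the tensor of $w_4W$ with one vertex of the first wheel deleted.

By Wick's rule, $E(\Phi)$ is a sum of tensors of three-legged diagrams. The disconnected ones contribute 0, as each has a closed component or a component with one leg. Restoring the deleted vertex turns the connected ones into terms of $\langle w_4W\rangle_c$. The other terms of $\langle w_4W\rangle_c$ have a bridge, and hence vanish by (V1). So, with a fixed sign,
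$$E(\Phi)=\pm\chi(\langle w_4W\rangle_c)\,\gamma. \tag{9}$$

Let $\xi_1,\dots,\xi_8$ be a basis of $\mathfrak g_1$. Since $\mathfrak g_0$ acts on $\mathfrak g_1$ with trace 0, induction and coinduction from $\mathfrak g_0$ to $\mathfrak g$ are isomorphic [2]. Consequently (cf. [5]) there is an even element
$$\zeta=\xi_1\cdots\xi_8+(\text{a combination of shorter products of the }\xi_i)$$
of $U(\mathfrak g)$ with $\mathfrak g\zeta\subseteq U(\mathfrak g)\mathfrak g_0$. So $\zeta$ sends $\mathfrak g_0$-invariants to $\mathfrak g$-invariants, in any module. Let $P$ denote the projection onto the $\mathfrak g_0$-invariants.

*Claim.* For each even linear function $\eta$ on $M$, the function $\eta\circ\zeta P$ is a multiple of contraction with $\gamma$.

*Proof.* We first show that this function is $\mathfrak g$-invariant. On the space of matrix coefficients of finite-dimensional $\mathfrak g$-modules, define an integral by sending $u\mapsto\eta(uv)$ to $\eta(\zeta Pv)$. It is invariant under one of the two commuting translation actions of $\mathfrak g$.

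For this action, the space is coinduced, hence induced, from the space of matrix coefficients of $\mathfrak g_0$. So its invariant linear functions form a line. The other action operates on this line by a character of $\mathfrak g$, which is trivial because $\mathfrak g$ is perfect. Hence $\zeta P$ annihilates $\mathfrak gM$.

It remains to show that each even $\mathfrak g$-homomorphism $\varphi:\bigwedge^2\mathfrak g\to\mathfrak g$ is a multiple of the bracket. By $\mathfrak g_0$-equivariance, $\varphi(\mathfrak s_i,\mathfrak s_j)=0$ for $i\ne j$. Also there are scalars $b_i$ with $\varphi(X,\xi)=b_i[X,\xi]$ for $X\in\mathfrak s_i$ and $\xi\in\mathfrak g_1$.

Applying $\xi$ to $\varphi(X,Y)=0$, for $X\in\mathfrak s_i$ and $Y\in\mathfrak s_j$, gives $b_i=b_j$. After subtracting a multiple of the bracket, $\varphi$ therefore vanishes on $\mathfrak g_0\times\mathfrak g_1$. Then $[\xi,\varphi(X,Y)]=0$ for all $X,Y\in\mathfrak g_0$, so $\varphi$ vanishes on $\mathfrak g_0\times\mathfrak g_0$. Applying $\xi$ to $\varphi(X,\xi')=0$ now gives $\varphi([\xi,X],\xi')=0$. Hence $\varphi=0$. □

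By (7), the restriction of $\Phi$ to $\mathfrak g_0$ equals $\Pi^2\psi$ for some $\mathfrak g_0$-invariant $\psi\in\mathcal O(\mathfrak g_0)\otimes M$. Let $\vartheta\in\mathcal O(\mathfrak g)$ be the product of the eight odd coordinates; it is $\mathfrak g_0$-invariant. We assert that, with a fixed sign,
$$\Phi=\pm\zeta(\vartheta\psi). \tag{10}$$

The part of the action of $\xi_i$ that lowers the degree in the odd coordinates is, up to sign, differentiation in the direction $[\xi_i,x]$, where $x\in\mathfrak g_0$. All eight of these operators are needed to remove $\vartheta$. So $\zeta(\vartheta\psi)$ restricts on $\mathfrak g_0$ to
$$\pm\det(\operatorname{ad}x|_{\mathfrak g_1})\,\psi=\pm\Pi^2\psi.$$

Moreover, a $\mathfrak g$-invariant element of $\mathcal O(\mathfrak g)\otimes M$ is determined by its restriction to $\mathfrak g_0$. Indeed, its component of lowest odd degree is annihilated by all the differentiations above. For generic $x$ their directions span $\mathfrak g_1$, so this component has odd degree 0. This proves (10).

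Since $E$ is $\mathfrak g$-invariant, (10) gives
$$E(\Phi)=\pm E(\vartheta)\,\zeta E_0(\psi).$$
Apply an even linear function $\eta$ with $\eta(\gamma)=1$. Contraction of $\psi$ with $\gamma$ gives a fixed multiple of $w_4W/\Pi^2$. So (9) and the Claim prove the proposition. ∎

Two closures can be computed directly. Interchanging adjacent legs of $w_4$ produces an error term with a triangle. So modulo $t\Gamma$ the legs of each copy of $w_4$ may be permuted freely. In particular, each term in which two legs of one copy are joined vanishes modulo $t\Gamma$. Counting the remaining pairings gives
$$\langle w_4^2\rangle_c\equiv\pm24\,x_3\theta,\qquad\langle w_4^3\rangle_c\equiv\pm1728\,x_5\theta\pmod{t\Gamma}. \tag{11}$$
By (V3) and the second congruence, $\kappa\ne0$ on a Zariski dense subset of the plane $\lambda_1+\lambda_2+\lambda_3=0$.

**Proposition 6.** *For each $m\ge0$, the $d(m)$ polynomials*
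$$E_0(e_1^{m-2h}\Pi^h),\qquad m/3\le h\le m/2, \tag{12}$$
*are linearly independent on the plane $\lambda_1+\lambda_2+\lambda_3=0$.*

**Proof.** Let $R_m$ be the space of symmetric polynomials of degree $m$ in $y_1,y_2,y_3$. By (8), $E_0$ maps $R_m$ onto the symmetric polynomials of degree $m$ in the $\lambda_i$. Their restrictions to the plane form a space of dimension $d(m)$. So it suffices to show that the polynomials (12) span this space.

Put $\partial_i:=\partial/\partial y_i$ and $D_i:=3+2y_i\partial_i$, and define
$$\mathcal D:=y_1D_2D_3+y_2D_1D_3+y_3D_1D_2.$$
By (8), $E_0(y_if)=\lambda_iE_0(D_if)$. Hence
$$E_0(\mathcal Df)=(\lambda_1+\lambda_2+\lambda_3)\,E_0(D_1D_2D_3f),$$
so we may compute in $R_m$ modulo $\mathcal DR_{m-1}$.

Let $V:=\sum_i(e_1-y_i)y_i\partial_i$ and $Q:=\sum_{i<j}\partial_i\partial_j$. With $\nu:=2k+3$,
$$\mathcal D(e_3^kf)=e_3^k(\nu^2e_1+2\nu V+4e_3Q)f.$$
The operator $V$ is a derivation with
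$$Ve_1=\tfrac12(e_1^2-\Pi),\qquad V\Pi=-12e_3.$$
From $\partial_i\Pi=4y_i-2e_1$ we obtain $\sum_i\partial_i\Pi=-2e_1$, $Q\Pi=-6$ and $\sum_{i<j}\partial_i\Pi\,\partial_j\Pi=-4\Pi$. Therefore
$$Q(e_1^a\Pi^j)=3a(a-1)\,e_1^{a-2}\Pi^j-j(4a+4j+2)\,e_1^a\Pi^{j-1}.$$

The monomials $M_{k,j}:=e_3^k\Pi^je_1^{m-3k-2j}$ with $3k+2j\le m$ form a basis of $R_m$. For $a:=m-1-3k-2j\ge0$, the formulas above give
$$\begin{aligned}\mathcal D(e_3^k\Pi^je_1^a)={}&\nu(\nu+a)\,M_{k,j}-8j(3\nu+2a+2j+1)\,M_{k+1,j-1}\\&-\nu a\,M_{k,j+1}+12a(a-1)\,M_{k+1,j}.\end{aligned} \tag{13}$$

Call $k+j$ the *level* of $M_{k,j}$. Fix a level $h$, and compute modulo $\mathcal DR_{m-1}$ and the monomials of higher level. Then the last two terms of (13) disappear. For $j\ge1$ the first two coefficients are nonzero, and $M_{k+1,j-1}$ exists precisely when $a\ge0$. Hence every monomial of level $h$ is congruent to a nonzero multiple of $M_{0,h}$.

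If $3h\le m-1$, then (13) with $(k,j)=(h,0)$ gives $M_{h,0}\equiv0$. In that case all monomials of level $h$ vanish.

By downward induction on the level, $R_m/\mathcal DR_{m-1}$ is spanned by the $M_{0,h}$ with $m/3\le h\le m/2$. ∎

**Proposition 7.** *For $n\ge2$, the elements $\langle w_4^bw_6^c\rangle_c$ with $b\ge2$ and $2b+3c=n$ form a basis of $\Gamma_n/t\Gamma_{n-1}$.*

**Proof.** There are $d(n-4)$ such elements. For $n=2,3,5$ the quotient is 0 by (6). For $n=4$ it is spanned by $x_3\theta$, by Proposition 4. It is nonzero, since $\dim\Gamma_4=2$ and $\dim\Gamma_3=1$ ([4]). So (11) settles this case.

Let $n\ge6$, and put $m:=n-4$ and $h:=b+c-2$. Then $h\ge1$ and $c=m-2h$. The conditions $b\ge2$ and $c\ge0$ say that $m/3\le h\le m/2$. By (7) and Proposition 5,
$$\chi(\langle w_4^bw_6^c\rangle_c)=\kappa\cdot24^b\,120^c\,E_0(e_1^{m-2h}\Pi^h).$$
The function $\chi$ vanishes on $t\Gamma$, and $\kappa\ne0$ on a Zariski dense subset of the plane. So by Proposition 6 these elements are linearly independent modulo $t\Gamma_{n-1}$. By (6) they form a basis. ∎

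This is the second statement of the theorem. For the first, note that $\langle w_2\rangle_c=\pm\theta$ spans $\Gamma_1$. Let $W$ be a nonempty product of wheels with $2k$ legs. The terms of $\langle w_2W\rangle_c$ arise from those of $\langle W\rangle_c$ by inserting $w_2$, in one of two ways, into one of the $k$ joining edges. So
$$\langle w_2W\rangle_c=\pm4k\,t\,\langle W\rangle_c.$$
Hence the span of the elements (1) is closed under multiplication by $t$. By Proposition 7 and induction on $n$, it contains each $\Gamma_n$. This proves the theorem. ∎
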